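\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ind}{ind}

\begin{document}
\title[Graph and ultragraph groupoids]{Classification of graph and
ultragraph groupoids via oriented chain complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

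\subjclass[2020]{Primary 46L35; Secondary 22A22, 37B10}
\keywords{Graph groupoids, ultragraphs, orbit equivalence, Cuntz splice}

\begin{abstract}
To a countable graph or ultragraph we associate a monoid, a filtered
two-term chain complex, and an orientation for each finite strongly
connected component. We prove that these data classify boundary-path
groupoids up to equivalence and, together with a scale, up to
isomorphism. In particular, we classify the $C^*$-algebras of
arbitrary countable graphs up to diagonal-preserving isomorphism. We
give an application to the Cuntz splice for infinite graphs.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines when two countable directed graphs, or more
generally two ultragraphs in the sense of \cite{Tom}, have isomorphic
groupoids. The groupoid of a graph was introduced as a tool for
studying its $C^*$-algebra \cite{KPRR}, but it carries finer
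information. Two graphs have isomorphic groupoids exactly when there
is a diagonal-preserving isomorphism of their $C^*$-algebras
\cite{BCW}, exactly when their Leavitt path algebras over $\Z$ are
$*$-isomorphic \cite{Car}, and exactly when they are continuously
orbit equivalent by a map which respects isolated eventually periodic
points \cite{CW}. Equivalence of groupoids corresponds in the same way
to diagonal-preserving stable isomorphism \cite{CRS}. So several
classification problems are one and the same.

For finite graphs, the solution comes from symbolic dynamics. Franks
\cite{Fr} classified the infinite irreducible shifts of finite type up
to flow equivalence by the cokernel of $1-A$ and the sign of
$\det(1-A)$. Matsumoto and Matui \cite{MM} showed that these
invariants, with the class of the unit, classify the corresponding
groupoids. Reducible shifts were classified by Boyle and Huang
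\cite{Bo, BH}, and Carlsen, Eilers, Ortega and Restorff \cite{CEOR}
proved that flow equivalence agrees with groupoid equivalence for all
shifts of finite type.

Much less has appeared on infinite graphs. Graphs without cycles are
covered by Krieger's theorem on AF groupoids \cite{Kr}. For graphs
with finitely many vertices, S{\o}rensen \cite{Sor} and Eilers,
Restorff, Ruiz and S{\o}rensen \cite{ERRS} give algebraic conditions
under which one graph can be turned into another by finitely many
moves that preserve the groupoid up to equivalence. Their arguments
depend on finite matrices. Bentmann and Meyer \cite{BM} point out the
difficulty of extending them to infinitely many vertices, and develop
a homological method instead. That method classifies purely infinite
graph $C^*$-algebras up to stable isomorphism, but does not keep track
of the diagonal.

For ultragraphs we use an idea of Katsura, Muhly, Sims and Tomforde
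\cite{KMST}. They replace the vertex set of an ultragraph by the
spectrum of an algebra of sets, approximate this spectrum by atoms,
and obtain the $K$-theory as the kernel and cokernel of one map
$\partial$. We
use the atoms to replace any ultragraph by a row-finite graph without
sinks. We then use the freedom to adjoin further compact open sets as
vertices to copy larger and larger finite pieces of each of two graphs
into the other. The usual $K$-theory map of a graph, also written
$\partial$, tells us how to do the copying.

The resulting invariant consists of the graph monoid, the complex
defined by $\partial$ with its filtration by ideals, and one
orientation for each finite strongly connected component other than a
cycle without exits. Our main result, Theorem~\ref{thm:main}, says
that this invariant is complete for groupoid equivalence, and that
adding a scale makes it complete for isomorphism. No hypothesis is
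placed on the numbers of vertices, edges or ideals, or on the cycles.
The filtered complex is an analogue of the block matrices of \cite{BH}
and is closely related to the obstruction class of \cite{BM}. The
orientation refines the sign of $\det(1-A)$, and is still defined when
that determinant vanishes.

All graphs and ultragraphs are countable, and we use the edge
conventions of \cite{KMST}. We say that $v$ \emph{connects} to $w$ if
there is a path, possibly of length zero, from $v$ to $w$. A
\emph{cycle} is a closed path of positive length whose edges have
distinct sources. An \emph{exit} of a cycle is an edge which is not on
the cycle but whose source is.

\vskip0.5em

In Section~\ref{sec:model} we reduce from ultragraphs to row-finite
graphs without sinks. In Section~\ref{sec:complex} we define the
invariant, and in Section~\ref{sec:sign} we show that groupoid
isomorphisms preserve it. Section~\ref{sec:moves} introduces two moves
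on graphs, which are used in Section~\ref{sec:match} to enlarge common
subgraphs. We prove the classification in Section~\ref{sec:main}, and
apply it to the Cuntz splice in Section~\ref{sec:splice}.

\section{Ultragraph groupoids and regular graphs}\label{sec:model}

We call a graph $E$ \emph{regular} if every vertex emits a finite,
nonzero number of edges. We write $X_E$ for its infinite-path space,
$Z(\mu)$ for the cylinder set of a finite path $\mu$, and $\sigma$ for
the shift. The groupoid $\Gamma_E$ consists of the triples
$(\nu x,|\nu|-|\mu|,\mu x)$, which we call \emph{germs} from $\mu x$
to $\nu x$.

\begin{definition}
A \emph{list} is a finite or infinite sequence $a=(a_i)$ of vertices
of $E$. We put $X_a=\bigsqcup_i Z(a_i)$, and let $\Gamma_E(a)$ be the
groupoid with unit space $X_a$ whose arrows between two points are the
germs between the underlying paths. The list is \emph{full} if every
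orbit of $\Gamma_E$ meets some $Z(a_i)$.
\end{definition}

An \emph{ultragraph} $\G=(G^0,\G^1,r,s)$ is defined like a graph,
except that each $r(e)$ is a nonempty set of vertices. Let $\G^0$ be
the collection of sets generated from the singletons and the sets
$r(e)$ by finite unions, intersections and relative complements. Let
$\Omega_\G$ be the spectrum of the $C^*$-subalgebra of
$\ell^\infty(G^0)$ generated by their characteristic functions. By
\cite[Section~4]{KMST}, $\Omega_\G$ contains $G^0$ as a discrete dense
open subset, and each $A\in\G^0$ has compact open closure
$\overline A$.

A \emph{boundary path} is either an infinite path $e_1e_2\cdots$,
where $s(e_{i+1})\in r(e_i)$, or a pair $(e_1\cdots e_n,\omega)$ with
$n\geq0$. In the second case $\omega\in\Omega_\G$ is not a vertex
emitting a finite nonzero number of edges, and
$\omega\in\overline{r(e_n)}$ if $n\geq1$. The source of a boundary
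path is $s(e_1)$, or $\omega$ if $n=0$. Let $U(A)$ be the set of
boundary paths with source in $\overline A$. The sets
$e_1\cdots e_nU(A)$, with $A\subset r(e_n)$ if $n\geq1$, generate an
algebra of sets, and this algebra is a basis of compact open sets for
the topology. The groupoid $\Gamma_\G$ consists of the triples
$(y,m-n,x)$ with $\sigma^my=\sigma^nx$. It is the boundary-path
groupoid \cite{Ye} of the topological graph constructed in
\cite[Section~5]{KMST}. When $\G$ is a graph, it is the usual graph
groupoid.

The following construction is a groupoid version of those in
\cite{DT, KMST2}.

\begin{proposition}\label{prop:model}
For each ultragraph $\G$ there are a regular graph $E$ and a full list
$a$ such that $\Gamma_\G\cong\Gamma_E(a)$.
\end{proposition}

\begin{proof}
Enumerate the singletons and the ranges as $A_1,A_2,\ldots$, allowing
repetitions, and choose $n(e)$ with $A_{n(e)}=r(e)$. An \emph{atom of
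level $n$} is a minimal nonempty set in the algebra generated by
$A_1,\ldots,A_n$. The graph $E$ has a vertex for each level and each
atom of that level which is not a singleton. It has a vertex $(v,0)$
for each $v\in G^0$, which also stands for the atom $\{v\}$ at every
level. If $v$ is a sink or an infinite emitter, it has further
vertices $(v,k)$ for $k\geq1$. The edges are as follows.
\begin{enumerate}
\item A non-singleton atom of level $n$ emits an unlabelled edge to
each atom of level $n+1$ which it contains.
\item If $s^{-1}(v)$ is finite and nonempty, then for each
$e\in s^{-1}(v)$ the vertex $(v,0)$ emits an edge labelled $e$ to each
atom of level $n(e)$ in $r(e)$.
\item For all other $v$, the vertex $(v,k)$ emits an unlabelled edge
to $(v,k+1)$. If $s^{-1}(v)=\{e_0,e_1,\ldots\}$ is infinite, then
$(v,k)$ also emits an edge labelled $e_k$ to each atom of level
$n(e_k)$ in $r(e_k)$.
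\end{enumerate}
For a vertex $w$ given by an atom $B$, put $U_w=U(B)$. For $w=(v,k)$
with $k\geq1$, let $U_w$ consist of the elements of $U(\{v\})$ which
do not begin with any $e_i$, $i<k$. Then $U_w$ is the disjoint union,
over the edges from $w$ to vertices $w'$, of the sets $U_{w'}$ or
$eU_{w'}$, according as the edge is unlabelled or has label $e$. So
each point of $U_w$ determines a path in $Z(w)$, and this map is
continuous.

The map is bijective, because a path determines its boundary path
through its labels. Indeed, a path with only finitely many labelled
edges ends either in $(v,k),(v,k+1),\ldots$, which determines
$\omega=v$, or in a decreasing chain of non-singleton atoms, whose
closures meet in a single point $\omega\in\Omega_\G\setminus G^0$.
Since $U_w$ is compact, we have a homeomorphism $Z(w)\to U_w$.

Let $a$ list the nonempty sets
$A_n\setminus(A_1\cup\cdots\cup A_{n-1})$, regarded as atoms of level
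$n$. The sets $U_{a_i}$ partition the boundary-path space. Reading
labels gives a homomorphism $\Gamma_E(a)\to\Gamma_\G$ which is a local
homeomorphism and is bijective on units. It is injective because every
cycle of $E$ has a labelled edge. Two paths in $E$ with the same
boundary path agree after unlabelled initial segments are deleted.
Hence the homomorphism is surjective and $a$ is full.
\end{proof}

We call any pair $(E,a)$ as in Proposition~\ref{prop:model} a
\emph{model} of $\G$. A regular graph, with a list of all of its
vertices, is a model of itself.

\section{The monoid and the complex of a regular graph}
\label{sec:complex}

Fix a regular graph $E$. Let $P_0(E)$ be the free abelian group on
$E^0$. A \emph{word} is an element of $P_0(E)$ with nonnegative
coefficients, and $a$ \emph{contains} $b$ if $a-b$ is a word. A finite
list determines a word, for which we use the same symbol. The
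\emph{rule} at $v$ is the word $\rho(v)=\sum_{s(e)=v}r(e)$. Let
$P_1(E)$ be the free abelian group on symbols $\delta_v$, $v\in E^0$,
which we call \emph{rows}, and define
\[
\partial\colon P_1(E)\to P_0(E),\qquad \partial\delta_v=v-\rho(v).
\]
For a finite set $W$ of vertices we put
$\delta_W=\sum_{v\in W}\delta_v$.

\begin{definition}
For a word $a$, the passage from $a+v$ to $a+\rho(v)$ is an
\emph{expansion} of $v$, and has chain $\delta_v$. The reverse step is
a \emph{contraction}, and has chain $-\delta_v$. A \emph{derivation}
is a finite sequence of steps, and its \emph{chain} is the sum of
their chains. The \emph{graph monoid} $M_E$ consists of the classes
$[a]$ of words modulo derivations.
\end{definition}

A derivation from $a$ to $b$ with chain $c$ satisfies
$\partial c=a-b$. In $M_E$ we write $m\leq n$ if $n\in m+M_E$. An
\emph{ideal} is a submonoid $I$ such that $m\leq n\in I$ implies
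$m\in I$, and $\gen a$ is the ideal generated by $[a]$. We put
$E^0_I=\{v:[v]\in I\}$. These vertices and their rows span a
subcomplex $P(E;I)$ of $P(E)$.

A set $H$ of vertices is \emph{closed at $v$} if
\[
v\in H\iff\supp\rho(v)\subset H,
\]
and it is \emph{closed} if it is closed at every vertex. The
\emph{closure} of a word is the smallest closed set containing its
support.

\begin{lemma}\label{lem:closure}
Let $a$ be a word and let $I=\gen a$.
\begin{enumerate}
\item The closure of $a$ is $E^0_I$. For $v\in E^0_I$, every
sufficiently long path from $v$ ends at a vertex to which some vertex
of $a$ connects.
\item If $u\in E^0_I$ lies on a cycle, then some vertex of $a$
connects to $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Steps preserve the property of being supported in a given closed set.
So a closed set containing $\supp a$ contains $E^0_I$, which is itself
closed. The vertices with the stated property of long paths form a
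closed set containing $\supp a$. This proves (1). The vertices which
do not connect to $u$ form a closed set, and (2) follows.
\end{proof}

A \emph{component} of $E$ is a strongly connected component which
contains a cycle. It is \emph{cyclic} if its vertices and edges form a
single cycle. For a component $C$, put $I_C=\gen u$ for any $u\in C$,
and let $T_C$ be the set of vertices in $E^0_{I_C}$ which connect to
$C$. Lemma~\ref{lem:closure} has the following consequences, which we
use without further comment.

A word in $E^0_{I_C}$ generates $I_C$ if and only if it meets $T_C$.
So the elements of $I_C$ which do not generate it form an ideal $J_C$,
with vertex set $E^0_{I_C}\setminus T_C$. This ideal is generated by
the ranges of the edges which leave $C$. Every sufficiently long path
in $T_C$ from a given vertex ends in $C$, so $C$ is the only component
in $T_C$.

We write $H_0(C)$ and $H_1(C)$ for the homology of
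$P(E;I_C)/P(E;J_C)$, which is the complex of the restriction of $E$ to
$T_C$. The subcomplex spanned by $C$ has the same homology.

If $C$ is cyclic, then $H_1(C)=\Z\delta_C$ and $H_0(C)=\Z$. Each
vertex of $C$ has class $1$, and each vertex of $T_C$ has positive
class. If $C$ is not cyclic, then each $u\in C$ has two distinct
first-return paths. Expanding along them gives $2[u]\leq[u]$, and
hence
\begin{equation}\label{eq:absorb}
[u]+m\leq[u]\quad\text{for all }m\in I_C.
\end{equation}
Thus $C$ is non-cyclic if and only if the generators $m$ of $I_C$
satisfy $2m\leq m$.

\begin{lemma}\label{lem:realize}
Suppose that $\gen a=\gen b=I$, and that $c\in P_1(E;I)$ satisfies
$\partial c=a-b$. Then $c$ is the chain of a derivation from $a$ to
$b$.
\end{lemma}

\begin{proof}
The equation $\partial c=a-b$ gives $[a]+m=[b]+m$, where
$m=\sum_v|c(v)|[v]\in I$. By \cite[Theorem~6.3]{AMP}, $M_E$ is
separative; that is, an element $m\in\gen a\cap\gen b$ can be
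cancelled from such an equation. So there is some derivation from $a$
to $b$, and we may assume that $a=b$ and $\partial c=0$.

For a cycle $\kappa$ in $E^0_I$, let $e_\kappa$ be the sum of the
ranges of its exits. Let $Y$ be the set of vertices to which a vertex
of some $e_\kappa$ connects. By Lemma~\ref{lem:closure}(2) we can
expand $a$ until it meets $\kappa$, expand once around $\kappa$, and
undo the initial expansions. This is a derivation from $a$ to
$a+e_\kappa$ with chain $\delta_\kappa$. In particular,
$[a]+[w]\leq[a]$ for every word $w$ in $Y$. The chains of derivations
from $a+w$ to $a+w'$, where $w,w'$ range over the words in $Y$, form a
group. It contains each $\delta_\kappa$, and each $\delta_v$ with
$v\in Y$.

We claim that it contains $c$. Since
$c(v)=\sum_{r(e)=v}c(s(e))$, every vertex of $\supp c$ can be reached
from a cycle in $\supp c$. If the vertex is not in $Y$, then it lies
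on that cycle, and the cycle misses $Y$. Exits of these cycles end in
$Y$, and no edge leaves $Y$. So $\supp c\setminus Y$ is a disjoint
union of cycles which receive no other edges from $\supp c$. Hence $c$
is constant on each of them, which proves the claim.

As $\partial c=0$, we obtain a derivation from some $a+w$ to itself
with chain $c$. Conjugate it by a derivation from $a$ to a word
containing $a+w$.
\end{proof}

We now define the signs. Let $\partial=1-L$ be an endomorphism of a
finite-dimensional real vector space $V$, and let
$j\colon\ker\partial\to\coker\partial$ be an isomorphism. Choose a
lift $\tilde\jmath\colon\ker\partial\to V$ and a projection $\pi$ onto
$\ker\partial$, and put
\[
\sgn(j)=\sgn\det(\partial+\tilde\jmath\pi)\in\{\pm1\}.
\]
Column operations show that the choices do not matter, and that
composing $j$ with an automorphism multiplies $\sgn(j)$ by the sign of
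its determinant. Block triangular form gives the following.

\begin{lemma}\label{lem:nil}
Suppose that $V_0\subset V$ is $L$-invariant and $L$ is nilpotent on
$V/V_0$. Then the inclusion of $V_0$ identifies the kernels, the
cokernels and the signs for $V_0$ with those for $V$.
\end{lemma}

For a finite component $C$ we take $V=\R^C$, identifying $\delta_v$
with $v$. This defines $\sgn_C(j)$ for each isomorphism
$j\colon H_1(C)\otimes\R\to H_0(C)\otimes\R$. A \emph{hull} of $C$ is
a finite set $W$ with $C\subset W\subset T_C$ such that every edge
from $W$ to $T_C$ ends in $W$. Every finite subset of $T_C$ lies in a
hull, and by Lemma~\ref{lem:nil} we may compute $\sgn_C$ on $\R^W$.

If $C$ is a cycle of length $n$, then the map $\delta_C\mapsto1$ has
sign $+1$. Indeed, for the rotation-invariant choices of
$\tilde\jmath$ and $\pi$, the determinant is
$n^{-1}\prod_{\zeta^n=1,\,\zeta\neq1}(1-\zeta)=1$.

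\begin{definition}\label{def:equiv}
Let $E$ and $F$ be regular graphs. An \emph{equivalence} $(\alpha,f)$
from $E$ to $F$ consists of an isomorphism $\alpha\colon M_E\to M_F$
and a chain homotopy equivalence $f=(f_0,f_1)\colon P(E)\to P(F)$ such
that
\begin{enumerate}
\item $f$, a homotopy inverse, and the two homotopies are
\emph{filtered}: they respect the subcomplexes $P(E;I)$ and
$P(F;\alpha I)$ for every ideal $I$;
\item if $\alpha[v]=[b]$, then
$f_0(v)-b\in\partial P_1(F;\gen b)$.
\end{enumerate}
It is \emph{oriented} if, in addition,
\begin{enumerate}
\item[(3)] there is a bijection $C\mapsto C'$ between the components
of $E$ and those of $F$ such that $\alpha I_C=I_{C'}$, and $C$ is
finite exactly when $C'$ is;
\item[(4)] for each finite component $C$ other than a cycle without
exits, we have $\sgn_{C'}(f_0jf_1^{-1})=\sgn_C(j)$ for one, and hence
every, $j$.
\end{enumerate}
It is \emph{strictly oriented} if (4) also holds for cycles without
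exits.
\end{definition}

In (4), $f_0$ and $f_1$ stand for the induced maps
$H_i(C)\to H_i(C')$. The monoid detects whether $C$ is cyclic and
whether $J_C=0$. So each of the three notions is preserved by
composition, by filtered homotopy, and by passage to a filtered
homotopy inverse.

\begin{lemma}\label{lem:strict}
If $(\alpha,f)$ is an oriented equivalence, then there is a strictly
oriented equivalence $(\alpha,f')$.
\end{lemma}

\begin{proof}
Choose a vertex $v$ in each cycle $C$ without exits at which (4)
fails. Send $\delta_v$ to $\delta_v-2\delta_C$, and fix the other rows
and all vertices. Since $\partial\delta_C=0$, this is a filtered
involution of $P(E)$. It reverses the signs at exactly the chosen
components. Compose $f$ with it.
\end{proof}

\section{Periodic orbits and invariance of the signs}\label{sec:sign}

Let $a$ and $b$ be finite lists. A \emph{table} $g\colon a\to b$ is a
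compact open set of germs from $X_a$ to $X_b$ on which the source and
range maps are bijective. It is given by partitions
$X_a=\bigsqcup Z(\mu_i)$ and $X_b=\bigsqcup Z(\nu_i)$ with
$r(\mu_i)=r(\nu_i)$, and consists of the germs of the maps
$\mu_ix\mapsto\nu_ix$. The shift gives a table
$t_v\colon v\to\rho(v)$, where $\rho(v)$ is listed according to a
fixed ordering of $s^{-1}(v)$.

A partition into cylinders arises from a sequence of expansions. So
every table is built from permutations and the $t_v^{\pm1}$ by
composition and concatenation. Let $\ind g$ be the chain of the
expansions which produce the $\mu_i$, minus that for the $\nu_i$. Any
two descriptions of $g$ have a common subdivision, and subdivision
does not change this difference. Hence $\ind g$ is well defined and is
additive under composition and concatenation. It lies in
$P_1(E;\gen a)$, and $\partial\ind g=a-b$. Conversely, every
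derivation gives a table whose index is its chain. A compact open set
$U=\bigsqcup Z(\mu_i)$ has a class $[U]=\sum[r(\mu_i)]$ in $M_E$,
which is invariant under bisections.

For the rest of this section, fix regular graphs $E$ and $F$, full
lists $a$ and $b$, and an isomorphism
$\varphi\colon\Gamma_E(a)\to\Gamma_F(b)$.

By fullness and compactness, for each $v\in E^0$ some bisection
carries $Z(v)$ into a finite disjoint union of copies of $X_a$. Apply
$\varphi$ in each copy, cut the image into cylinders $Z(\nu)$, and
shift each of these onto $Z(r(\nu))$. We obtain a finite list
$\Theta v$ in $F$ and a homeomorphism
$\theta\colon Z(v)\to X_{\Theta v}$. The same bisections and $\varphi$
carry germs from $x$ to $y$ bijectively and continuously to germs from
$\theta x$ to $\theta y$, respecting composition. Extending by
concatenation, we get a functor $\Theta$ on finite lists and tables
which takes permutations to permutations.

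In the same way $\varphi^{-1}$ gives a functor $\Theta'$. Composing
the chosen bisections gives tables $\eta_v\colon v\to\Theta'\Theta v$
which, extended by concatenation, form a natural isomorphism. The same
holds for $\Theta\Theta'$. So $\alpha[v]=[\Theta v]$ defines an
isomorphism $M_E\to M_F$, and $\alpha[U]=[\varphi U]$ for compact open
$U\subset X_a$.

\begin{lemma}\label{lem:functor}
Put $f_0(v)=\Theta v$ and $f_1(\delta_v)=\ind\Theta(t_v)$. Then
$(\alpha,f)$ is an equivalence.
\end{lemma}

\begin{proof}
The properties of the index show that $f$ is a filtered chain map, and
Definition~\ref{def:equiv}(2) is clear. For every table $g$ we have
\begin{equation}\label{eq:ind}
\ind\Theta(g)=f_1(\ind g),
\end{equation}
since this holds for the generators. Define $f'$ from $\Theta'$, and
put $h(v)=\ind\eta_v$. Then $h$ is filtered and
$\partial h=1-f_0'f_0$. Taking indices in
$\Theta'\Theta(t_v)\eta_v=\eta_{\rho(v)}t_v$ gives
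$h\partial=1-f_1'f_1$. The other composite is treated in the same way.
\end{proof}

Let $C$ be a component of $E$ and put $T=T_C$. Write $X_T$ and $X_C$
for the spaces of infinite paths in $T$ and in $C$. The continuous
$\Z$-valued cocycles on the germs between points of $X_T$ are exactly
the maps
\[
\chi_\psi(\nu x,|\nu|-|\mu|,\mu x)
=\sum_{0\leq k<|\mu|}\psi(\sigma^k\mu x)
-\sum_{0\leq k<|\nu|}\psi(\sigma^k\nu x),
\]
where $\psi\colon X_T\to\Z$ is locally constant. For a periodic
$\sigma$-orbit $\gamma$, put $\psi(\gamma)=\sum_{x\in\gamma}\psi(x)$.

The groupoid orbits with nontrivial isotropy correspond to the
periodic $\sigma$-orbits. Such a $\sigma$-orbit lies in $X_C$ exactly
when all sufficiently small compact open neighborhoods of its points
generate $I_C$. So there is a component $C'$ of $F$ with
$\alpha I_C=I_{C'}$, and $\theta$ induces a bijection
$\gamma\mapsto\gamma'$ between the periodic orbits in $X_C$ and those
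in $X_{C'}$.

A path from a vertex of $E^0_{I_C}$ lies in $X_T$ exactly when it has
no compact open neighborhood with class in $J_C$. Hence $\theta$
matches the paths in $T$ with the paths in $T'=T_{C'}$. For a locally
constant $\psi'\colon X_{T'}\to\Z$, we may therefore define
$\theta^*\psi'$ by $\chi_{\theta^*\psi'}=\chi_{\psi'}\circ\theta$.

\begin{lemma}\label{lem:orbits}
The component $C$ is finite if and only if $C'$ is. If $C$ is not a
cycle without exits, then $(\theta^*\psi')(\gamma)=\psi'(\gamma')$ for
all $\psi'$ and $\gamma$.
\end{lemma}

\begin{proof}
Suppose that $C$ is finite and $C'$ is infinite. Fix descriptions of
the tables $\Theta(t_v)$, $v\in C$, and choose an edge $e$ of $C'$
which appears in none of them. Let $\psi'$ be the characteristic
function of $Z(e)$. Then $\theta^*\psi'$ vanishes on $X_C$, so its
cocycle vanishes on the isotropy there. But $\chi_{\psi'}$ does not
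vanish on the isotropy of a periodic path through $e$. This
contradiction, and symmetry, prove the first assertion.

Let $x=\mu\mu\cdots\in\gamma$, with $|\mu|=|\gamma|$. The isotropy
group of $x$ has two generators, the germs of $y\mapsto\mu y$ and of
$\mu y\mapsto y$. The first map takes arbitrarily small neighborhoods
of $x$ into themselves. The second does so only if $x$ is isolated,
that is, only if $C$ is a cycle without exits. Otherwise this property
distinguishes the generators, and it is preserved by $\theta$ and by
conjugation. The value of $\chi_\psi$ on the second generator is
$\psi(\gamma)$.
\end{proof}

The use of attracting germs and of weighted zeta functions in this
setting is due to Matsumoto and Matui \cite{MM, MM2}. We need to
extract the first nonvanishing coefficient of the reciprocal of such a
zeta function.

\begin{proposition}\label{prop:necessary}
The equivalence $(\alpha,f)$ is oriented.
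\end{proposition}

\begin{proof}
Only Definition~\ref{def:equiv}(4) remains. Let $C$ be a finite
component which is not a cycle without exits. A compactly supported
locally constant function $X_T\to\Z$ has a class in $H_0(C)$, the
characteristic function of $Z(\mu)\cap X_T$ having the class of
$r(\mu)$. Transport along bisections preserves classes, and transport
by $\theta$ acts on them as $f_0$.

For $v\in T$, let $j_\psi(\delta_v)$ be the class of the restriction
of $\psi$ to $Z(v)\cap X_T$, and put $j_\psi=0$ on $P_1(E;J_C)$. For a
table $g$ between lists in $E^0_{I_C}$, evaluating $\chi_\psi$ on the
germs of $g$ over $X_T$ gives a function with class $j_\psi(\ind g)$.
Indeed, this holds for permutations and the $t_v$, and both sides are
additive. Applying the same fact in $F$ to $\Theta(t_v)$, we find that
\begin{equation}\label{eq:cap}
f_0\,j_\psi=j_{\psi'}f_1\quad\text{when }\psi=\theta^*\psi'.
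\end{equation}
From now on we restrict these maps to $H_1$.

If $\psi'$ is the characteristic function of $Z(\mu)$ for a path $\mu$
from $u$ to $v$ in $C'$, then $j_{\psi'}(c)$ is $c(u)$ times the class
of $v$. As $C'$ is strongly connected, these maps span all the
rational linear maps from $H_1(C')$ to $H_0(C')$. The two groups have
the same rank, so we can choose $\psi'$ such that $j_{\psi'}$ is an
isomorphism over $\R$. By \eqref{eq:cap}, it suffices to show that
$\sgn_C(j_\psi)=\sgn_{C'}(j_{\psi'})$ for $\psi=\theta^*\psi'$.

Let $V_N$ be the space of real functions on $X_C$ which depend only on
the first $N$ edges, and put $(\cL h)(x)=\sum_{\sigma y=x}h(y)$. Then
$\cL V_N\subset V_{N-1}$ for $N\geq1$, and $1-\cL$ acts on $V_0=\R^C$
as $\partial$. So we may compute $\sgn_C$ on $V_N$, where
$h\mapsto\cL(\psi h)$ is a lift of $j_\psi$ if $N$ is large. Put
$\Delta(t)=\det(1-\cL t^\psi)$ on $V_N$. If $\pi$ is a projection onto
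$\ker(1-\cL)$ and $k$ is its rank, then
\[
\Delta(e^{-\varepsilon})
=\varepsilon^k\det(1-\cL+\cL\psi\pi)+O(\varepsilon^{k+1}).
\]
Hence $\sgn_C(j_\psi)$ is the sign of $\Delta(e^{-\varepsilon})$ for
small $\varepsilon>0$. Define $\cL'$ and $\Delta'$ from $C'$ and
$\psi'$. It remains to prove that $\Delta=\Delta'$.

Apply Lemma~\ref{lem:orbits} in both directions to the constant
function $1$. We obtain functions $\ell$ on $X_C$ and $\ell'$ on
$X_{C'}$ with $\ell(\gamma)=|\gamma'|$ and $\ell'(\gamma')=|\gamma|$.
For large $N$, the operators below are weighted adjacency matrices of
the graphs of paths of length $N$. The usual product formula for such
determinants gives
\[
\det(1-\cL\,p\,q^{\ell}t^\psi)
=\prod_\gamma\big(1-p^{|\gamma|}q^{|\gamma'|}t^{\psi(\gamma)}\big)
=\det(1-\cL'p^{\ell'}q\,t^{\psi'})
\]
as formal power series in $p$ and $q$. The outer terms are Laurent
polynomials, so we may set $p=q=1$.
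\end{proof}

\section{Moves on regular graphs}\label{sec:moves}

\begin{definition}
We use two \emph{moves} on a regular graph $F$.
\begin{enumerate}
\item We may \emph{adjoin} a new vertex whose rule is any nonzero word
in the old vertices.
\item Given a vertex $v$ and a derivation from $\rho(v)$ to $b$ which
does not use the rule at $v$, we may \emph{rewrite} the rule at $v$ as
$b$.
\end{enumerate}
\end{definition}

Neither move changes the monoid, and the reverse of a rewriting is a
rewriting. Let $F'$ be the new graph. For the first move, $P(F)$ is a
subcomplex of $P(F')$. For the second, let $d$ be the chain of the
derivation. We identify $P(F')$ with $P(F)$ by declaring that the new
row at $v$ is $\delta_v+d$ and that the other rows are unchanged. Thus
rewriting changes the basis of a fixed complex, and the rule at $v$ is
always $v-\partial\delta_v$.

\begin{lemma}\label{lem:moves}
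Each move induces a strictly oriented equivalence.
\end{lemma}

\begin{proof}
When $y$ is adjoined, the inclusion has the retraction
$y\mapsto\rho(y)$, $\delta_y\mapsto0$, with homotopy
$y\mapsto\delta_y$, and the components do not change.

For a rewriting, the identification is a filtered isomorphism. We may
assume that the derivation is a single expansion of some $w\neq v$. If
$w$ occurs in $\rho(w)$, then the same pairs of vertices are joined by
paths of positive length in the two graphs. Otherwise this is still
true for vertices other than $w$, and every cycle of either graph has
such a vertex. So the components correspond, and differ at most by
$w$. On a common hull of corresponding finite components, the change
of basis has determinant $1$. Hence the signs agree.
\end{proof}

The next proposition is a relative form of the positive factorization
results of Franks \cite{Fr} and Boyle \cite{Bo}. We need a version
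which uses only row operations and fixes all but a prescribed finite
set of rules.

\begin{proposition}\label{prop:factor}
Let $F$ and $F'$ be regular graphs with the same vertices, whose rules
$\rho$ and $\rho'$ agree outside a finite set $S$. Let $H$ be a set of
vertices, and suppose that
\begin{enumerate}
\item in each graph, every vertex of $S$ has closure $H$, and some
vertex of $S$ lies in a non-cyclic component;
\item there are $\delta_v'\in P_1(F)$ for $v\in S$, supported in $H$,
such that $\rho'(v)=v-\partial\delta'_v$ and
$\det(\delta'_v(w))_{v,w\in S}=1$.
\end{enumerate}
Then, after the same two vertices are adjoined to both graphs, $F$ can
be turned into $F'$ by rewriting at $S$ and at the new vertices, in
such a way that the row at each $v\in S$ becomes $\delta_v'$.
\end{proposition}

\begin{proof}
Choose $u,u'\in S$ in non-cyclic components of $F$ and $F'$
respectively. Adjoin to both graphs a vertex $u_1$ with rule $u$ and a
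vertex $u_1'$ with rule $u'$, and add them to $S$ and $H$. Now
$|S|\geq3$. Rewriting either graph at $S$ preserves closures and
preserves (2).

In $F$, expand along two first-return paths to rewrite $\rho(u)$ as a
word $2u+e$. Then rewrite $\rho(u)$ as $u+u_1+e$, and rewrite
$\rho(u_1)$ as $u+u_1+e$. Do the same at $u'$ in $F'$. We may thus
assume that $S$ contains distinct vertices $z_1,z_2$ whose rules in
$F$ both contain $z_1+z_2$, and a similar pair $z_1',z_2'$ for $F'$.

Choose a finite set $Y_0\subset H$ which contains $S$ and, for each
$v\in S$, the supports of $\rho(v)$, $\rho'(v)$ and $\delta_v'$, the
vertices of a path from $v$ to $z_1$ in $F$, and those of a path from
$v$ to $z_1'$ in $F'$. For a finite set $X_1$ with
$Y_0\subset X_1\subset H$, let $Y$ be the smallest set containing
$z_1$ which is closed in $F$ at the vertices of $X_1$. It is finite.
Define $Y'$ similarly from $F'$ and $z_1'$. If $X_1$ is large enough,
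both sets contain $Y_0$. Each is then closed at $X_1$ in both graphs,
so $Y=Y'$. Put $X=X_1\cap Y$. The rules at $X$ are supported in $Y$,
and replacing $X_1$ by $X$ does not change $Y$.

Let $\Lambda$ be the span of the rows at $X$, and let $\Lambda_0$ be
the span of those at $X\setminus S$. Call $h\in\Lambda$
\emph{positive} if $-\partial h$ is a word with support exactly $Y$.
Adding a large multiple of a positive element makes any element of
$\Lambda$ positive. A \emph{positive basis} is a family
$(h_v)_{v\in S}$ of positive elements with determinant $1$ in
$\Lambda/\Lambda_0=\Z^S$. Each positive basis defines a graph, with
the old rules outside $S$.

We first rewrite $F$ at $S$, using only rules at $X$, so that its rows
form a positive basis. Expand $z_1$ once in the rule at $z_2$. The new
rule contains $2z_2$, and its support is the union of the old supports
of $\rho(z_1)$ and $\rho(z_2)$. Call a vertex \emph{available} if it
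occurs in a word derived from $z_2$ by rules at
$X\setminus\{z_1\}$. Since $z_2$ can be duplicated, every word in
available vertices is contained in a word so derived. Therefore the
available vertices form a set which contains $z_1$ and is closed at
$X$ for the old rules, and so includes $Y$.

As $z_2$ occurs in $\rho(z_1)$, we can now make the row at $z_1$
positive. Take the other $v\in S$ in order of decreasing distance to
$z_1$ within $X$. Expand $\rho(v)$ along a shortest path until it
contains $z_1$, and then expand $z_1$ twice. This makes the row at $v$
positive. The same argument applies to $F'$.

It remains to connect any two positive bases by rewriting. Suppose
that one is obtained from the other by adding the row at some
$w\in X\setminus\{v\}$ to the row at $v$. Since $w$ occurs in the rule
at $v$, this is a rewriting, and so is its reverse.

Suppose next that the two bases have the same row $h_z$ at some $z$.
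As $\mathrm{SL}_n(\Z)$ is generated by elementary matrices, the other
rows are related modulo $h_z$ by a sequence of additions and
subtractions of rows. Before each operation, add a large multiple of
$h_z$ to the row which is to be changed, so that it stays positive. At
the end, adjust the multiples of $h_z$ one at a time. All the
intermediate bases are positive.

In general, let $h$ and $h'$ be the two rows at $z$. Since $|S|\geq3$,
their images lie in a direct summand of $\Z^S$ of corank one. Choose
$k\in\Lambda$ whose image spans a complement, and choose $N$ such that
$h''=k+Nh$ is positive. Fix $z''\in S\setminus\{z\}$. Each of the
pairs $(h,h'')$ and $(h',h'')$, placed at $z$ and $z''$, extends to a
basis with determinant $1$. Adding multiples of $h''$ to the remaining
rows makes both of these bases positive. We now have four positive
bases, each sharing a row with the next.
\end{proof}

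\section{Common subgraphs}\label{sec:match}

\begin{definition}
A \emph{match} between regular graphs $E$ and $F$ consists of a
strictly oriented equivalence $(\alpha,f)$ and finite sets
$R\subset V=E^0\cap F^0$ such that
\begin{enumerate}
\item $\alpha[v]=[v]$ and $f_0(v)=v$ for $v\in V$;
\item for $v\in R$, the rules at $v$ in $E$ and $F$ agree and are
supported in $V$, and $f_1(\delta_v)=\delta_v$.
\end{enumerate}
The \emph{common subgraph} $D$ has vertex set $V$ and the edges with
source in $R$. To \emph{extend} the match is to apply moves to $F$
which do not rewrite at $R$, to compose $f$ with the induced
equivalences and change it by a filtered homotopy, and to enlarge $V$
and $R$ so as to obtain a new match.
\end{definition}

Auxiliary vertices are always given new names. We identify $M_E$ with
$M_F$ by means of $\alpha$.

\begin{lemma}\label{lem:symmetric}
Given a match, $f$ has a filtered homotopy inverse $g$ which defines a
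match between $F$ and $E$ with the same $V$ and $R$. Moreover,
$g_1f_1(c)=c$ whenever $\partial c$ is supported in $V$.
\end{lemma}

\begin{proof}
Start with filtered maps such that $1-gf=\partial h+h\partial$. Let
$h'\colon P_0(F)\to P_1(E)$ agree with $h$ on $V$ and vanish on the
other vertices. Replacing $g$ by $g+\partial h'+h'\partial$ replaces
$h$ by $h-h'f_0$, which vanishes on $V$. Both assertions follow.
\end{proof}

\begin{lemma}\label{lem:vertex}
A match can be extended by adding any $y\in E^0\setminus V$ to $V$.
\end{lemma}

\begin{proof}
Adjoin $y$ to $F$, with a rule representing $\alpha[y]$. By
Definition~\ref{def:equiv}(2), we have $y-f_0(y)=\partial c$ for some
$c\in P_1(F;\gen y)$. Let $h$ send $y$ to $c$ and the other vertices
to zero, and replace $f$ by $f+\partial h+h\partial$.
\end{proof}

We now turn to rules. In the next three lemmas, $x\in V\setminus R$ is
a vertex whose rule $w$ in $E$ is supported in $V$. Put
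\[
I=\gen x,\qquad c=f_1(\delta_x)\in P_1(F;I),
\]
so that $\partial c=x-w$. In order to add $x$ to $R$, it is enough to
make the row of $F$ at $x$ equal to $c$, by moves which do not rewrite
at $R$. If a derivation from $w$ to $w'$ uses only rules at $R$ and
has chain $k$, then it is also enough to make this row equal to $c+k$,
since we can then rewrite $w'$ as $w$.

\begin{lemma}\label{lem:acyclic}
Suppose that $x$ lies on no cycle of $E$, or lies in a cyclic
component which is not contained in $R\cup\{x\}$. Then the match can
be extended by adding $x$ to $R$.
\end{lemma}

\begin{proof}
Let $B$ be the set of vertices of $V\cap E^0_I$ which connect to $x$
in $D$. By Lemma~\ref{lem:closure}(2), a cycle in $E^0_I$ which
connects to $x$ lies in a component containing $x$. The hypothesis
therefore implies that $D$ has no cycle in $B$, and that $w$ has no
vertex in $B$.

In $F$, adjoin a vertex $x'$ with the same rule as $x$, and rewrite
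the rule at $x$ as $x'$. Now $F$ has no cycle in $B$. So we can define
an additive map $h\colon P_0(F)\to P_1(F)$ recursively by
\[
h(v)=\delta_v+h(\rho(v))\quad(v\in B),\qquad h(v)=0\quad(v\notin B).
\]
The map $\pi=1-\partial h$ expands a word until it has no vertex in
$B$. We have $h(x)=\delta_x$ and $h(w)=0$.

By Lemma~\ref{lem:realize}, there is a derivation from $x$ to $w$ in
$F$ with chain $c$. For each $v\notin B\cup R$ whose rule it uses,
rewrite $\rho(v)$ as $\pi(\rho(v))$. The new row is
$(1-h\partial)\delta_v$. If it uses the rule at some
$v\in R\setminus B$, then $\rho(v)$ has no vertex in $B$, and the same
formulas hold without rewriting. For $v\in B$ we have
$\pi(v)=\pi(\rho(v))$ and $(1-h\partial)\delta_v=0$.

Applying $\pi$ to the derivation therefore gives a derivation in the
new graph from $x'$ to $w$. It uses no rule at $B$, and its chain is
$(1-h\partial)c=c-\delta_x$. Rewriting along it makes the row at $x$
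equal to $c$.
\end{proof}

In the remaining cases $x$ lies in a component $C$ of $E$. Let $C'$ be
the corresponding component of $F$, and put $J=J_C$ and $T=T_{C'}$. We
have $C'\not\subset R$. Indeed, otherwise $C'$ would be strongly
connected in $E$, with no edges to other vertices of $T_C$. It would
then equal $C$, contradicting $x\notin R$.

\begin{lemma}\label{lem:cyclic}
If $C$ is cyclic and $C\subset R\cup\{x\}$, then the match can be
extended by adding $x$ to $R$.
\end{lemma}

\begin{proof}
Expanding $w$ around $C$, we may replace $w$ by $x+e$, where $e$
generates $J$, and replace $c$ by $f_1(\delta_C)$. The class of $x$
generates $H_0(C)$, so it generates $H_0(C')=\Z$. Being positive, it
equals $1$. Since $f$ is strictly oriented, it follows that
$c\equiv\delta_{C'}$ modulo $P_1(F;J)$.

Choose $u_0\in C'\setminus R$ and expand its rule around $C'$. The
rule becomes $u_0+e_0$, where $e_0$ generates $J$, and the row becomes
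congruent to $c$. We shall transfer this loop to $x$.

Suppose that $u,u'\notin R$ are distinct and have rules $u+e'$ and
$u+b$, where $[b]\leq[e']=[e_0]$. Choose $b'$ with $[b+b']=[e']$.
Rewrite the rule at $u$ as $u+b+b'$, and then as $u'+b'$. Then rewrite
the rule at $u'$ as $u'+b'+b$. The loop is now at $u'$, and the new
row at $u'$ is congruent modulo $P_1(F;J)$ to the old row at $u$.

If $x\neq u_0$, then $x$ lies on no cycle of the present graph. By
Lemma~\ref{lem:closure}(1), we can expand its rule to
$nu_0+v_1+\cdots+v_m$ with $[v_i]\leq[e_0]$. Here $n=1$, because $x$
has class $1$. For $i=1,\ldots,m$ in turn, adjoin $u_i$ with rule
$u_{i-1}+v_i$, contract this word to $u_i$ in the rule at $x$, and
transfer the loop from $u_{i-1}$ to $u_i$. The rule at $x$ is now
$u_m$, and we transfer the loop to $x$, taking $b=0$.

We have arranged that the rule at $x$ is $x+e'$, where $e'$ generates
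$J$, and that $c-\delta_x\in P_1(F;J)$. As
$\partial(c-\delta_x)=e'-e$, Lemma~\ref{lem:realize} gives a
derivation from $e'$ to $e$ with chain $c-\delta_x$. It uses only
rules at $F^0_J$, so we may rewrite along it.
\end{proof}

\begin{lemma}\label{lem:noncyclic}
If $C$ is not cyclic, then the match can be extended so that $x\in R$.
\end{lemma}

\begin{proof}
We construct a graph $F'$ with $\delta_x'=c$ which satisfies the
hypotheses of Proposition~\ref{prop:factor}, with $H=F^0_I$ and with
$S\subset T\setminus R$ meeting $C'$. Hypothesis (1) is then automatic
for $F$.

\emph{Case 1: $C\not\subset R\cup\{x\}$.} Take a shortest path in $C$
from $x$ to a vertex $y\notin R\cup\{x\}$. Then $y\in V$. Expanding
along this path, we may assume that $y$ occurs in $w$; this changes
$c$ only by rows at $R$. Let $g$ be as in Lemma~\ref{lem:symmetric}.
The coefficient of $\delta_x$ in $g_1(\,\cdot\,)$ is a functional
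which takes the value $1$ on $c$, and vanishes on $P_1(F;J)$ and on
the rows at $R$. Hence the coefficients of $c$ at $T\setminus R$ have
greatest common divisor $1$.

Choose a finite set $S\subset T\setminus R$ which contains $x$, $y$, a
vertex of $C'$, and $\supp c\cap(T\setminus R)$. By adjoining a vertex
with rule $x$ if necessary, we may assume that $|S|\geq3$. Let $S^+$
consist of $S$ and the supports of its rules in $F$. By
\eqref{eq:absorb}, there is $k\in P_1(F;I)$ such that $-\partial k$ is
a word containing every vertex of $S^+$. The restrictions $c|_S$ and
$k|_S$ lie in a direct summand of $\Z^S$ of corank one. So there is a
basis $(d_v)_{v\in S}$ of $\Z^S$ with determinant $1$ such that
$d_x=c|_S$, and $k|_S$ is a combination of the $d_v$ with $v\neq y$.
Put
\[
\delta_x'=c,\qquad\delta_y'=d_y+Nk,\qquad
\delta_v'=d_v+N'\delta_y'\quad(v\in S\setminus\{x,y\}).
\]
The determinant is still $1$. For large $N$ and $N'$, each
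$-\partial\delta_v'$ with $v\neq x$ is a word containing every vertex
of $S^+$.

These rows define $F'$. In $F'$, the vertex $y$ has two loops, and
every vertex of $S$ connects to $y$. The closure of $y$ in $F'$
contains $S^+$, so it is closed in $F$ and contains $H$. Since $H$ is
closed in $F'$, hypothesis (1) holds for $F'$.

\emph{Case 2: $C\subset R\cup\{x\}$.} Now $C$ and $C'$ are finite. Let
$W$ be a hull of $C$ containing $V\cap T_C$. The vertices of
$W\setminus C$ lie on no cycle of $E$. So by Lemmas~\ref{lem:vertex}
and~\ref{lem:acyclic}, we may first extend the match so that
$V\cap T_C=W$ and $W\setminus R=\{x\}$. Choose a hull $W\sqcup Q$ of
$C'$ in $F$ containing $\supp c\cap T$, and put $S=\{x\}\cup Q$.

Modulo $J$, the map $f$ restricts to a map
\begin{equation}\label{eq:hulls}
(\Z^W\to\Z^W)\longrightarrow(\Z^{W\sqcup Q}\to\Z^{W\sqcup Q})
\end{equation}
which is an isomorphism on homology. It is the identity on the
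subcomplex spanned by the vertices of $W$ and the rows at
$W\setminus\{x\}$. Passing to the quotients by this subcomplex, we see
that the map $\Z^S\to\Z^Q$ induced by $\partial$ is onto, with kernel
freely generated by $c|_S$. For each $v\in Q$, choose
$d_v\in\Z^S$ mapping to $v$. Then $c|_S$ and the $d_v$ form a basis of
$\Z^S$, say with determinant $\epsilon=\pm1$. Each $v-\partial d_v$ is
supported in $W\cup F^0_J$.

Consider the graph on $W\cup F^0_J$ with the rules of $E$ at $W$ and
those of $F$ at $F^0_J$. In it, $x$ lies in the non-cyclic component
$C$. The closure of $x$ contains the ranges of the edges leaving $C$,
hence $F^0_J$, and hence $W$. Apply \eqref{eq:absorb} to this graph.
We obtain a combination $k$ of $c$ and the rows at
$(W\setminus\{x\})\cup F^0_J$ such that each $v-\partial(d_v+k)$,
$v\in Q$, is a word in $W\cup F^0_J$ containing $x$.

Define $F'$ by $\delta_x'=c$ and $\delta'_v=d_v+k$. The determinant is
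still $\epsilon$. In $F'$, every vertex of $S$ connects to $x$. The
closure of $x$ contains $W\cup F^0_J$ and $Q$, and therefore the rest
of $T$, where the rules are unchanged. So it is $H$, and hypothesis
(1) holds for $F'$.

Finally, \eqref{eq:hulls} factors through the complex of $F'$ on
$W\sqcup Q$. The first factor is an inclusion, which preserves signs
by Lemma~\ref{lem:nil}. The second is the identity on vertices and a
change of basis with determinant $\epsilon$ on rows, so it multiplies
signs by $\epsilon$. Since $f$ is oriented, $\epsilon=1$.
\end{proof}

Lemmas~\ref{lem:vertex}--\ref{lem:noncyclic} together give the
following.

\begin{proposition}\label{prop:extend}
A match between $E$ and $F$ can be extended so that $R$ contains any
given finite subset of $E^0$.
\end{proposition}

\section{The classification theorem}\label{sec:main}

Let $D$ be a row-finite graph, possibly with sinks, and let $L_\Z(D)$
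be its Leavitt path algebra over $\Z$. Let $\cA(D)$ be the additive
$*$-category whose objects are the finite lists, and whose morphisms
from $a$ to $b$ are the matrices with $(i,j)$ entry in
$b_iL_\Z(D)a_j$. The Cuntz--Krieger relations say precisely that the
column $t_v=(e^*)_{s(e)=v}$ is a unitary from $v$ to $\rho(v)$
whenever $v$ is not a sink. So an additive $*$-functor
$\cA(D)\to\cA(D')$ preserving concatenation amounts to a choice of a
list for each vertex and of a unitary for each $t_v$.

If $E$ is regular, then $L_\Z(E)$ is the convolution ring of compactly
supported locally constant functions $\Gamma_E\to\Z$ \cite{CS}. In
this way tables become unitaries, and the two meanings of $t_v$ agree.
For any list $a$, the convolution ring of $\Gamma_E(a)$ is the ring
$L_E(a)$ of finite matrices with $(i,j)$ entry in $a_iL_\Z(E)a_j$. The
idea of the next lemma comes from \cite{JS, Car}.

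\begin{lemma}\label{lem:rigid}
If $L_E(a)\cong L_F(b)$ as $*$-rings, then
$\Gamma_E(a)\cong\Gamma_F(b)$.
\end{lemma}

\begin{proof}
A projection $p$ satisfies $p(x)=\sum_{s(\gamma)=x}p(\gamma)^2$ at
each unit $x$. Being integer-valued, it is the characteristic function
of a set of units. The same formula for $u^*u$ and $uu^*$ shows that
the partial isometries $u$ are the $\pm1$-valued functions on compact
open bisections. Two of them have the same support exactly when each
is the product of the other with a difference of projections. So the
$*$-ring determines the inverse semigroup of compact open bisections,
and this determines the groupoid \cite{Ex}.
\end{proof}

\begin{proposition}\label{prop:sufficient}
Let $(\alpha,f)$ be an oriented equivalence from $E$ to $F$. Then
there is a fully faithful additive $*$-functor
$\Theta\colon\cA(E)\to\cA(F)$, preserving concatenation, such that
$[\Theta v]=\alpha[v]$ for all $v\in E^0$.
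\end{proposition}

\begin{proof}
We first observe that a move from a graph $G$ to a graph $G'$ gives a
fully faithful $*$-functor $\cA(G')\to\cA(G)$, which fixes the old
vertices and the unitaries of the unchanged rules. If $y$ is adjoined,
send $y$ to $\rho(y)$ and $t_y$ to the identity. This is inverse to
the inclusion, up to the natural unitary given by $t_y$. If the rule
at $v$ is rewritten, send the new $t_v$ to $gt_v$, where $g$ is a
table for the derivation. As $g$ is built from permutations and the
$t_w$ with $w\neq v$, the assignment $t_v\mapsto g^*t_v$ defines an
inverse.

By Lemma~\ref{lem:strict}, we may start with a match between $E_0=E$
and $F_0=F$ in which $V$ is empty. By Lemma~\ref{lem:symmetric}, we
may apply Proposition~\ref{prop:extend} in either direction. Doing so
repeatedly gives matches between graphs $E_n$ and $F_n$ with common
subgraphs $D_0\subset D_1\subset\cdots$. When a vertex enters $R$, we
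fix an identification of the edges which it emits in the two graphs.
The moves give fully faithful functors
\[
\Phi_n\colon\cA(E_n)\to\cA(E),\qquad\Psi_n\colon\cA(F_n)\to\cA(F).
\]
Later moves do not rewrite the rules of $D_n$. So the restrictions to
the categories $\cA(D_n)$ are compatible, and they define functors
$\Phi$ and $\Psi$ on $\cA(D_\infty)$, where $D_\infty=\bigcup D_n$.
For every vertex $v$ of $D_\infty$ we have
$[\Psi v]=\alpha[\Phi v]$.

The graded uniqueness theorem \cite[Theorem~5.3]{Tom2} says that a
graded homomorphism on $L_\Z(D_n)$ is injective if it kills no nonzero
multiple of a vertex. Hence $\cA(D_n)$ embeds in $\cA(E_n)$ and in
$\cA(F_n)$, and so $\Phi$ and $\Psi$ are faithful.

Let $a$ and $b$ be finite lists in $D_n$, and let
$g\colon\Phi a\to\Phi b$ be a morphism. At any stage $m\geq n$ we have
$g=\Phi_m(g')$, where $g'$ involves finitely many edges of $E_m$. If
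we put their sources into $R$ at the next stage, then $g$ lies in the
image of $\Phi$. The same applies to $\Psi$. Each stage creates only
countably many such requirements, so we can meet all of them by
dovetailing. We can also arrange that every vertex of $E$ enters $R$.
Then $\Phi$ and $\Psi$ are fully faithful, and $\Phi$ restricts to an
isomorphism from the full subcategory on the lists in $E^0$ onto
$\cA(E)$. Compose its inverse with $\Psi$.
\end{proof}

\begin{definition}
Two sequences in $M_F$ are \emph{interlaced} if there are
$m_1,m_2,\ldots\in M_F$ such that
\[
(m_1,\ m_2+m_3,\ m_4+m_5,\ldots)\quad\text{and}\quad
(m_1+m_2,\ m_3+m_4,\ldots)
\]
are obtained from the first and the second sequence, respectively, by
summing consecutive finite blocks. Finite sequences are padded with
zeros.
\end{definition}

Two finite sequences are interlaced exactly when they have the same
sum.

\begin{theorem}\label{thm:main}
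Let $\G$ and $\G'$ be countable graphs or ultragraphs, with models
$(E,a)$ and $(F,b)$.
\begin{enumerate}
\item The groupoids $\Gamma_\G$ and $\Gamma_{\G'}$ are equivalent if
and only if there is an oriented equivalence from $E$ to $F$.
\item They are isomorphic if and only if there is an oriented
equivalence $(\alpha,f)$ from $E$ to $F$ such that $(\alpha[a_i])_i$
and $([b_i])_i$ are interlaced.
\end{enumerate}
\end{theorem}

\begin{proof}
We prove (2) for $\Gamma_E(a)$ and $\Gamma_F(b)$, where $a$ and $b$
are arbitrary full lists. An isomorphism $\varphi$ gives an oriented
equivalence by Proposition~\ref{prop:necessary}. By compactness, there
is an exhaustion $U_1\subset U_2\subset\cdots$ of $X_b$ whose terms
are alternately of the form $\varphi(X_{a'})$ and $X_{b'}$, for finite
initial segments $a'$ of $a$ and $b'$ of $b$. Put $U_0=\emptyset$. The
classes $m_i=[U_i\setminus U_{i-1}]$ give an interlacing.

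Conversely, suppose that $(\alpha,f)$ and the $m_i$ are given.
Proposition~\ref{prop:sufficient} gives $L_E(a)\cong L_F(\Theta a)$,
so $\Gamma_E(a)\cong\Gamma_F(\Theta a)$ by Lemma~\ref{lem:rigid}. Let
$d$ be a concatenation of finite lists representing
$m_1,m_2,\ldots$. The lists $\Theta a$ and $d$ can be cut into blocks
with the same classes. A union of tables between corresponding blocks
gives $\Gamma_F(\Theta a)\cong\Gamma_F(d)$. In the same way
$\Gamma_F(b)\cong\Gamma_F(d)$. This proves (2).

By \cite{CRS}, two ample Hausdorff groupoids with $\sigma$-compact
unit spaces are equivalent if and only if their products with the full
equivalence relation on $\N$ are isomorphic. Taking this product
amounts to repeating each entry of $a$ and $b$ infinitely often. By
fullness, every element of $M_F$ is then dominated by a finite initial
sum of any tail of either sequence. So we can choose
$m_1,m_2,\ldots$ one after another, and the interlacing condition
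holds automatically. Thus (1) follows from (2).
\end{proof}

\begin{remark}
For graphs, Theorem~\ref{thm:main}(2) and \cite{BCW} classify the
$C^*$-algebras up to diagonal-preserving isomorphism, while
Theorem~\ref{thm:main}(1) and \cite{CRS} classify them up to
diagonal-preserving stable isomorphism. If a finite component has
vertex matrix $A$ with $\det(1-A)\neq0$, then
Definition~\ref{def:equiv}(4) says just that the sign of this
determinant is preserved. So the theorem extends the classification in
\cite{MM}, as well as the one obtained by combining \cite{CEOR} with
\cite{Bo, BH}.
\end{remark}

\section{The Cuntz splice}\label{sec:splice}

For graphs with finitely many vertices and no cyclic components, the
Cuntz splice accounts for the whole difference between groupoid
equivalence and stable isomorphism of $C^*$-algebras \cite{ERRS, CRS}.
In this section we prove a counterpart for graphs with infinitely many
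vertices and possibly infinitely many components.

Let $F$ be a regular graph whose components are finite and non-cyclic,
and choose a vertex $u$ in each component. For a set $\Sigma$ of
components, let $F_\Sigma$ be obtained by performing a Cuntz splice at
the chosen vertex of each member of $\Sigma$. That is, we add vertices
$u_1$ and $u_2$, and give $u$, $u_1$ and $u_2$ the rules
\[
\rho(u)+u_1,\qquad u+u_1+u_2,\qquad u_1+u_2.
\]

\begin{lemma}\label{lem:splice}
There is an equivalence from $F_\Sigma$ to $F$ which satisfies
Definition~\ref{def:equiv}(3) and reverses the signs at exactly the
components in $\Sigma$.
\end{lemma}

\begin{proof}
In either graph, \eqref{eq:absorb} shows that for generators $m,n$ of
$\gen u$ the equation $n+k=m$ has a solution $k$ which is again a
generator. So the generators form a group. Define
$\alpha\colon M_{F_\Sigma}\to M_F$ by fixing the old vertices, and
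sending $u_1$ to the identity of this group and $u_2$ to the inverse
of $[u]$. This respects the rules.

In $M_{F_\Sigma}$, the rule at $u_2$ shows that $[u_1]$ is the
identity of the group, and the rule at $u_1$ shows that $[u_2]$ is
inverse to $[u]$. Hence $[u]=[\rho(u)]$ there, and the inclusion of
vertices induces a surjection $M_F\to M_{F_\Sigma}$. It is a right
inverse of $\alpha$, so $\alpha$ is an isomorphism.

Let $f$ fix the old vertices and rows, kill $u_1$, $\delta_{u_1}$ and
$\delta_{u_2}$, and send $u_2$ to $-u$. This is a chain map which
satisfies Definition~\ref{def:equiv}(2) and has a filtered section in
each degree. Its kernel is a direct sum of the contractible complexes
\[
\partial\delta_{u_1}=-(u_2+u),\qquad\partial\delta_{u_2}=-u_1.
\]
So $f$ is a filtered homotopy equivalence. At a spliced component,
replace $u_2$ by $u_2+u$ in the basis of vertices, and choose
$\tilde\jmath$ and $\pi$ compatibly with $f$. Then
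$\partial+\tilde\jmath\pi$ is block triangular. Its diagonal blocks
are the corresponding matrix for $F$ and the $2\times2$ matrix just
displayed, whose determinant is $-1$. The other components are
unchanged.
\end{proof}

\begin{theorem}
Let $E$ and $F$ be regular graphs whose components are finite and
non-cyclic. If $C^*(E)\otimes\cK\cong C^*(F)\otimes\cK$, then there is
a set $\Sigma$ of components of $F$ such that $\Gamma_E$ and
$\Gamma_{F_\Sigma}$ are equivalent.
\end{theorem}

\begin{proof}
By \cite[Theorem~7.1]{AMP}, the natural map from $M_E$ to the monoid
of Murray--von Neumann classes of projections over $C^*(E)$ is an
isomorphism. So the stable isomorphism induces an isomorphism
$\alpha\colon M_E\to M_F$. It also induces functors $\Theta$ and
$\Theta'$ as in Section~\ref{sec:sign}, with unitary matrices over the
$C^*$-algebras in place of tables.

We extend the index to these unitaries. The Toeplitz algebra of $E$
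acts on the Hilbert space spanned by the finite paths ending at each
vertex $v$. The kernel of its quotient map onto $C^*(E)$ is the direct
sum of the algebras of compact operators on these spaces. A lift of a
unitary $g\colon a\to b$ therefore has a Fredholm index $n_v$ at each
$v$, which is zero for almost all $v$. Put
$\ind g=\sum n_v\delta_v$. This is additive, lies in
$P_1(E;\gen a)$, and equals $\delta_v$ on $t_v$. So it extends the
index of tables.

Let $I=\gen a$, and let $E_I$ be the restriction of $E$ to $E^0_I$. By
\cite{Pim}, the Toeplitz algebra of $E_I$ has $K_0=P_0(E;I)$ and
$K_1=0$, and the inclusion of the kernel induces $\partial$. Hence, on
automorphisms of $a$, the index is given by an isomorphism of
$K_1(C^*(E_I))$ onto $\ker\partial\cap P_1(E;I)$. Now $C^*(E_I)$ is a
full corner in the ideal of $C^*(E)$ generated by the vertices of $a$.
So $\Theta$ takes automorphisms of index zero to automorphisms of
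index zero.

Comparing an arbitrary unitary $g\colon a\to b$ with a table shows
that $\partial\ind g=a-b$. By Lemma~\ref{lem:realize}, $g$ is then the
product of a table and an automorphism of index zero. Thus
\eqref{eq:ind} holds for all unitaries, and likewise for $\Theta'$.
The proof of Lemma~\ref{lem:functor} now gives an equivalence
$(\alpha,f)$.

We check Definition~\ref{def:equiv}(3). Let $C$ be a component of $E$,
and let $T$ be the set of vertices of $F$ which generate
$\alpha I_C$. Since $\alpha J_C$ is an ideal, the rule at each vertex
of $T$ meets $T$. Pick $v_0\in T$. As $2[v_0]\leq[v_0]$, there is
$c\in P_1(F;\alpha I_C)$ such that $-\partial c$ is a word containing
$v_0$. If $T$ contained no cycle, we could recursively define an
additive function $\lambda$ which is $0$ on vertices outside $T$, is
$1$ on $T\setminus\supp c$, and satisfies
$\lambda(v)=\lambda(\rho(v))$ on $T\cap\supp c$. Then $\lambda>0$ on
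$T$ and $\lambda(\partial c)=0$, which is impossible. So $T$ contains
a component $C'$, and $\alpha I_C=I_{C'}$. By symmetry this is a
bijection between components.

Let $\Sigma$ be the set of components at which $f$ reverses the sign.
Composing $(\alpha,f)$ with an inverse of the equivalence of
Lemma~\ref{lem:splice} gives an oriented equivalence from $E$ to
$F_\Sigma$, and Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
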